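# Near-Exact Distance Oracles Subject to Any Number of Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected graph with $n$ vertices and edge weights in $[1,W]$. We study data structures that receive two vertices and a set $D$ of failed vertices and edges, and estimate the distance between the two vertices in $G-D$. For every constant $\epsilon>0$ we obtain two deterministic oracles of stretch $1+\epsilon$.

- The first handles up to $d$ failures. It has size $\tilde O(dn^2\log W)$ and query time $\tilde O(d^5\log\log W)$.
- The second needs no bound on the number of failures. It has size $n^{2+o(1)}\log W$ and query time $\tilde O(|D|^5\log\log W)$.

Both are built in polynomial time. The best previous $(1+\epsilon)$-stretch oracle for vertex failures, due to Duan, Gu and Ren, has size $n^{2+1/c}(\log n/\epsilon)^{O(d)}\log W$ for a constant $c\ge1$. Even for edge failures, earlier oracles of this stretch had either an exponential dependence on $d$ or a query time polynomial in $n$. Any oracle of stretch below $3$ needs $\Omega(n^2)$ bits.

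## 1 Introduction

When a few nodes or links of a network go down, we would like to learn the new distances in time governed by the number of failures rather than by the size of the network. A *sensitive distance oracle* for a graph $G=(V,E)$ answers queries $(u,v,D)$, where $D$ is a set of failures and $u,v\in V\setminus D$. It has *stretch* $\alpha$ if its answer always lies between $\delta_{G-D}(u,v)$ and $\alpha\cdot\delta_{G-D}(u,v)$, where $\delta_{G-D}$ is the distance in $G-D$.

For one or two failures, exact answers are possible with near-quadratic space and at most logarithmic query time [DTCR08, DP09]. For $d$ edge failures, Chechik, Cohen, Fiat and Kaplan [CCFK17] achieved stretch $1+\epsilon$ with query time polynomial in $d$ and $\log n$, but with space exponential in $d$.

Duan, Gu and Ren [DGR21] extended this to vertex failures. They also gave a second oracle, with polynomial space and stretch $\mathrm{poly}(d,\log n)$. Recently Long [Lon26] obtained polynomial space together with a large constant stretch, following the edge-failure result of Haeupler, Long, Roeyskoe and Saranurak [HLRS26].

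To our knowledge, no oracle for either kind of failure was known to combine stretch $1+\epsilon$, polynomial space, and query time $\mathrm{poly}(d,\log n)$. We construct one.

### 1.1 Our Results

Throughout, $D$ may contain both vertices and edges, and $\tilde O$ hides $\mathrm{poly}(\log n)$ factors.

**Theorem 1.1 (main).** *For every undirected graph with weights in $[1,W]$ and every $0<\epsilon\le1$, there are deterministic oracles of stretch $1+\epsilon$ with the following bounds.*

*(a) For every $d\ge1$, an oracle for $|D|\le d$ with space $\tilde O(\epsilon^{-2}dn^2\log W)$ and query time $\tilde O(\epsilon^{-4}d^5\log\log W)$.*

*(b) For every integer $1\le t\le\log n$, an oracle for arbitrary $D$ with space $\tilde O((c_0/\epsilon)^{t+1}n^2\log W)$ and query time $\tilde O((c_0/\epsilon)^{t+1}n^{2/t}|D|^3\log\log W)$. Here $c_0$ is an absolute constant.*

*The preprocessing time of each oracle is polynomial in its space bound.*

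Part (a) suits small failure sets and part (b) suits large ones. Together they cover the whole range.

**Corollary 1.2.** *For every constant $\epsilon>0$, one can build in deterministic polynomial time an oracle of size $n^2\,2^{O(\sqrt{\log n})}\log W$ that answers every query $(u,v,D)$ with stretch $1+\epsilon$ in time $\tilde O(|D|^5\log\log W)$.*

The table compares these bounds with earlier work for constant $\epsilon$ and $W=\mathrm{poly}(n)$. Here $c\ge1$ is a constant and $k\ge1$ is a parameter.

| Failures | Stretch | Space | Query time | Reference |
|---|---|---|---|---|
| edges | $1+\epsilon$ | $n^2(\log n)^{O(d)}$ | $\tilde O(d^5)$ | [CCFK17] |
| edges | $1$ | $O(dn^4)$ | $d^{O(d)}$ | [DR22] |
| edges | $1$ | $\tilde O(d^4n^2)$ | $(d\log n)^{O(d^2)}$ | [DG24] |
| edges | $O(k^4)$ | $\tilde O(d^4n^{1+1/k})$ | $\tilde O(d^5n^{1/k})$ | [HLRS26] |
| vertices | $1+\epsilon$ | $n^{2+1/c}(\log n)^{O(d)}$ | $\tilde O(d^{2c+6})$ | [DGR21] |
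| vertices | $\tilde O(d^{c+2})$ | $\tilde O(d^3n^{2+1/c})$ | $\tilde O(d^{2c+9})$ | [DGR21] |
| vertices | $O(k^6)$ | $\tilde O(d^2n^{1+1/k})$ | $\tilde O(d^5n^{1/k})$ | [Lon26] |
| both | $1+\epsilon$ | $\tilde O(dn^2)$ | $\tilde O(d^5)$ | Theorem 1.1(a) |
| both, $d$ not given in advance | $1+\epsilon$ | $n^{2+o(1)}$ | $\tilde O(d^5)$ | Corollary 1.2 |

An oracle of stretch below $3$ determines the edges of an unweighted bipartite graph, so it needs $\Omega(n^2)$ bits even without failures [TZ05]. In the setting of the table, the space in Corollary 1.2 is therefore optimal up to a factor $n^{o(1)}$. The space in part (a) is optimal up to polylogarithmic factors when $d=\mathrm{poly}(\log n)$.

We do not know whether the factor $n^{o(1)}$ can be made polylogarithmic for all sizes of $D$ at once. Also, our oracles report distances only, whereas those of [DGR21] can retrieve a path as well.

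### 1.2 A Brief Overview

**Paths with few edges.** Suppose the replacement path has at most $\beta$ edges. Encode the edge lengths in the exponents of a matrix $A$, and store $(I-A)^{-1}$ to $\tilde O(\beta/\epsilon)$ bits. Failures are then a low-rank update, as in the algebraic oracle of van den Brand and Saranurak [BS19]. In general $\beta$ can be as large as $n$, so we add shortcuts to the graph. The difficulty is that one failure may lie on the underlying paths of very many shortcuts.

**Keeping invalid shortcuts.** Oracle (a) does not try to remove all invalid shortcuts. It deletes $\tilde O(d^2/\epsilon)$ nodes, after which the remaining invalid shortcuts lie in $\tilde O(d)$ regions of small diameter in $G-D$. A walk that uses them can be repaired with one detour per region. To estimate a distance near $\rho$, we work at a scale where these diameters are $\epsilon\rho/\tilde O(d)$.

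**Robust separators.** The regions come from a recursive decomposition of $G$. Each separator consists of disjoint short paths, and after $d$ failures all but $\tilde O(d)$ of these paths remain close to one another.

The closest earlier structure is Long's hierarchy of clusters with expanding terminal sets [Lon26]. His analysis also pays only once for each damaged cluster. That hierarchy uses fractional length-constrained cuts and sampling. Ours comes from a deterministic exchange argument, modeled on the proofs that minimal balanced separators are well linked [Räc02, LPS25].

**On oracle (b).** The factor $d$ in the space of oracle (a) comes from the small scale. Oracle (b) uses shortcuts of congestion about $n^{1/t}$, so it can afford to delete every invalid one. As in [CCFK17, DGR21], it then assembles the answer from paths between a few vertices near the failures. The number of shortcuts on each such path does not depend on $|D|$.

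### 1.3 More Related Work

**Sensitivity oracles.** Connectivity under vertex failures admits oracles of near-linear size [DP20, LS22]. For distances under few edge failures, subquadratic space is possible with stretch $3+\epsilon$ in unweighted graphs [BCC+23].

**Algebraic methods.** Path counting and matrix inverses are standard tools for dynamic reachability [KS02, San04], and encoding lengths in exponents goes back to Yuval [Yuv76]. The algebraic distance oracles of [BS19, KS23] are exact and work in directed graphs, but their query time is polynomial in $n$.

### 1.4 Notation

Logarithms are to base 2, and $L=\lceil\log n\rceil+1$. Space is measured in words, and an edge weight fits in a word. We write $|P|$ for the length of a path or walk $P$, and $P[x,y]$ for a subpath. The subpath $P[x,y)$ omits $y$. Balls are closed. In all bounds we take $W\ge4$ and $|D|\ge1$, and we assume $u\ne v$.

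For a query, let $F$ consist of the failed vertices and the endpoints of the failed edges. Thus $|F|\le2|D|$, and $G-F$ is a subgraph of $G-D$.

We prove stretch $1+O(\epsilon)$ and rescale $\epsilon$ afterwards. We may assume $1/n\le\epsilon\le1/2$, since for smaller $\epsilon$ Dijkstra's algorithm meets the bounds. Until Section 5, the weights are integers in $[1,n^3]$, so finite distances are less than $n^4$.

## 2 A Hierarchy of Robust Separators

Fix a *scale* $\sigma>0$, and put
$$R=16L^2\sigma,\qquad \lambda=256L^3,\qquad \Delta=16LR=\lambda\sigma .$$

### 2.1 Separators Made of Short Paths

Let $\emptyset\ne C\subseteq V$. Let $\mathcal B$ be a family of vertex-disjoint paths in $G[C]$, each of length at most $4R$. We call its members *rods*. The family is *balanced* if every ball of radius $R$ in $G[C]-V(\mathcal B)$ has at most $|C|/2$ vertices. The family of all single vertices is balanced, and adding a rod preserves balance.

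**Lemma 2.1.** *Let $r,r'$ be distinct rods of a balanced family $\mathcal B$. If neither $\mathcal B\setminus\{r\}$ nor $\mathcal B\setminus\{r'\}$ is balanced, then $G[C]$ has a path of length at most $4R$ from $r$ to $r'$ whose interior avoids $V(\mathcal B)$.*

*Proof.* Some ball $X$ of radius $R$ in $G[C]-V(\mathcal B\setminus\{r\})$ has more than $|C|/2$ vertices. It meets $r$, since otherwise it would be a ball of $G[C]-V(\mathcal B)$. Take a corresponding ball $X'$ for $r'$.

The two balls intersect, so $X\cup X'$ contains a walk of length at most $4R$ from $r$ to $r'$. This walk meets no other rod. A minimal $r$–$r'$ path within it is as required. ∎

**Lemma 2.2.** *In polynomial time we can compute a balanced family for $C$ and a data structure of size $\tilde O(|C|)$ with the following property. Given $F\cap C$, of size $f$, it lists at most $36L^3f$ rods, called* pruned, *in $\tilde O(f)$ time. The union of the other rods, called the* core *of $C$, avoids $F$. Any two vertices of the core are at distance at most $\Delta$ in $G-F$.*

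*Proof.* A *link* between two rods is a path in $G[C]$ of length at most $4R$ joining them. Start with the family $\mathcal B$ of all single vertices. Whenever the procedure below finds a balanced family with fewer rods, restart with that family. There are at most $|C|$ restarts. If the family becomes empty, we are done.

**Linking a matching.** Suppose we are given disjoint pairs of rods. Process them in turn on a working copy $\mathcal B'$ of $\mathcal B$. If one rod of the current pair can be dropped from $\mathcal B'$ without losing balance, drop it. Otherwise Lemma 2.1 gives a link whose interior avoids $V(\mathcal B')$. Add this interior, if it is nonempty, to $\mathcal B'$ as a new rod.

If more than half of the pairs cause a drop, then $|\mathcal B'|<|\mathcal B|$ and we restart. Otherwise at least half of the pairs are linked. Their links are vertex-disjoint, because the added interiors and the rods of linked pairs are never dropped. Discard $\mathcal B'$ and repeat with the unlinked pairs. After at most $L$ rounds all pairs are linked, and each vertex lies on at most $L$ links.

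**Embedding a cube.** Let $h=\lceil\log|\mathcal B|\rceil<L$. Map the *positions* $\{0,1\}^h$ onto the rods, with one or two positions per rod. The pairs of distinct rods that have adjacent positions in the hypercube form a graph of maximum degree at most $2h$. Split this graph greedily into at most $4h$ matchings, and link each matching. Every vertex now lies on at most $4L^2$ links.

**Pruning.** We use a counting argument familiar from faulty butterfly networks (see [LMS98]). *Mark* a position if $F$ meets its rod or one of the links of its rod. A vertex of $F$ marks at most $2+16L^2\le18L^2$ positions. We store this list for every vertex.

For $0\le j\le h$, a *block of order $j$* is a set of $2^j$ positions that agree on all coordinates after the $j$th. A block is *dense* if at least a $1/(2L)$ fraction of it is marked. Prune every rod that has a position in a dense block.

The maximal dense blocks are disjoint, so at most $2L\cdot18L^2f$ rods are pruned. We find them in $\tilde O(f)$ time by counting marks in the blocks that contain a marked position. A marked position is itself a dense block, so the core avoids $F$.

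Let $p$ be a position of an unpruned rod, and let $I_j$ be the block of order $j$ containing $p$. Put $S_0=\{p\}$. Let $S_j$ consist of $S_{j-1}$ and the unmarked positions obtained from $S_{j-1}$ by flipping coordinate $j$. Then $S_j\subseteq I_j$. As $I_j$ is not dense,
$$|S_j|\ge2|S_{j-1}|-\frac{2^j}{2L},\qquad\text{and hence}\qquad \frac{|S_h|}{2^h}\ge1-\frac h{2L}>\frac12 .$$

For any two such positions $p$, the sets $S_h$ therefore intersect. So the two positions are joined by at most $2h$ cube edges through unmarked positions. The corresponding rods and links avoid $F$, and their total length is at most $(4h+1)\cdot4R\le\Delta$. ∎

### 2.2 The Hierarchy

A *hierarchy* is a rooted tree of vertex sets, called *clusters*, with root $V$. Each cluster $C$ carries the rods given by Lemma 2.2, and their union is $\mathrm{bag}(C)$. The children of $C$ partition $C\setminus\mathrm{bag}(C)$, and each has size at most $|C|/2$. Thus a hierarchy has at most $L$ levels, and its bags partition $V$.

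A vertex $x$ is *padded* in the hierarchy if the following holds for every cluster $C$: each path of length at most $\sigma$ in $G[C]-\mathrm{bag}(C)$ that starts at $x$ lies within one child of $C$. The next fact is immediate.

**Observation 2.3.** *A path of length at most $\sigma$ that starts at a padded vertex meets the bag of the deepest cluster containing the path.*

**Lemma 2.4.** *In polynomial time we can construct at most $2L$ hierarchies such that every two distinct vertices are both padded in one of them.*

*Proof.* Suppose that $U$ pairs are not yet served. Give each vertex $x$ a weight $\mu(x)$ equal to the number of these pairs containing it, so $\mu(V)=2U\le n^2$. We build one hierarchy from the top down by ball growing [Awe85].

To form the children of $C$, start with the graph $G[C]-\mathrm{bag}(C)$. Choose a remaining vertex of positive weight, and let $B(s)$ be its ball of radius $s$ in the remaining graph. Take the least $j\ge0$ with
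$$\mu\big(B((2j+2)\sigma)\big)\le\Big(1+\frac1{4L}\Big)\,\mu\big(B(2j\sigma)\big).$$
Remove $B((2j+1)\sigma)$, make it a child, and repeat. When only vertices of weight zero remain, make each of them a child.

Since $(1+1/(4L))^{4L}\ge2$, we have $j\le8L\log n$, and so $(2j+1)\sigma\le R$. By balance, every child has size at most $|C|/2$.

Suppose a path from a vertex $x$ of positive weight violates the padding condition at $C$. Consider the first removed child that meets this path. The path is intact at that moment, and it has vertices both inside and outside the child. Hence $x\in B((2j+2)\sigma)\setminus B(2j\sigma)$. This set has at most $1/(4L)$ times the weight of the child.

Summing over all children on all levels, the unpadded vertices have weight at most $\mu(V)/4=U/2$. So at most $U/2$ pairs remain unserved, and $2L$ repetitions suffice. ∎

Fix these hierarchies. Clusters of different hierarchies are regarded as distinct. A cluster is *affected* if it meets $F$. Unaffected clusters have no pruned rods. Each vertex lies in at most $2L^2$ clusters, so
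$$\sum_C|F\cap C|\le2L^2|F|. \tag{1}$$
A vertex is *dirty* if it lies in the bag of some affected cluster, and *clean* otherwise.

### 2.3 Auxiliary Graphs

Both oracles use a graph $H$ obtained from $G$ by adding new nodes and edges incident to them. Every node has a *location* in $V$, and a vertex of $G$ is its own location. A query deletes $D$ and some of the new nodes. We write $H_D$ for the graph that remains. An edge of $H_D$ is *safe* if its length is at least the distance in $G-D$ between the locations of its ends. The edges of $G-D$ are safe.

**Intervals and gates.** Split the vertex sequence of each rod recursively into halves, down to single vertices. The resulting subpaths, including the rod itself, are its *intervals*. We add the following $\tilde O(n)$ nodes. All their edges have length $\Delta$.

- Each interval has a node adjacent to all its vertices. A query deletes this node if the interval meets $F$.
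- Each rod has a *gate*, adjacent to all its vertices and to the other gates of its cluster. A query deletes the gate if the rod is pruned.

Each of these nodes is located at the first vertex of its interval or rod. By Lemma 2.2, and since $4R\le\Delta$, all their surviving edges are safe.

A *zone* is a set of one of three kinds:

- the nonempty core of an affected cluster;
- an interval of a pruned rod that is maximal among the intervals avoiding $F$;
- a single non-failed vertex of $F$.

**Lemma 2.5.** *The numbers of affected clusters, zones, deleted interval nodes and deleted gates are all $O(L^5|D|)$. These deleted nodes, and one vertex of each zone, can be listed in $\tilde O(|D|)$ time. Every non-failed dirty vertex lies in a zone. Two vertices of a zone are at distance at most $\Delta$ in $G-D$, and are joined in $H_D$ by at most three edges of length $\Delta$.*

*Proof.* By (1) and Lemma 2.2, there are $O(L^2|F|)$ affected clusters and $O(L^5|F|)$ pruned rods. A vertex lies on one rod per hierarchy, so $O(L^2|F|)$ intervals meet $F$. A zone of the second kind is a whole pruned rod or a half of an interval that meets $F$. This gives the counts and the listing. To find a vertex of a core, scan the rods of the cluster until an unpruned one appears.

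A dirty vertex outside $F$ lies in a zone of the first kind if its rod is unpruned, and in one of the second kind otherwise. A non-failed vertex of $F$ is a zone itself. The last claim follows from Lemma 2.2 and the gates for the first kind, and from the interval and its node for the second. ∎

**Gadgets.** Each oracle also adds a *gadget* for every cluster $C$, consisting of at most $|C|$ new nodes and their edges. A query never deletes a node from the gadget of an unaffected cluster.

**Definition 2.6.** The gadgets are *$\tau$-accurate* if the following holds. Let $P$ be a path of length at most $\sigma$ whose ends are both padded in some hierarchy. Suppose that the deepest cluster of this hierarchy containing $P$ is unaffected. Then $H_D$ has a walk between the ends of $P$ with at most $\tau$ edges and length at most $|P|+\epsilon\sigma$.

**Lemma 2.7.** *Suppose the gadgets are $\tau$-accurate, and let $P$ be a path in $G-D$ whose vertices are all clean. Then $H_D$ has a walk between its ends with length at most $|P|+\epsilon(|P|+\sigma)$ and at most $(\tau+1)(|P|/\sigma+1)$ edges.*

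*Proof.* Cut $P$ greedily into maximal pieces of length at most $\sigma$, separated by single edges. A piece together with the following edge has length greater than $\sigma$, so there are at most $|P|/\sigma+1$ pieces.

For a piece with distinct ends, choose a hierarchy in which both ends are padded. By Observation 2.3, the bag of the deepest cluster containing the piece has a clean vertex. That cluster is therefore unaffected. Apply Definition 2.6 to each such piece, and keep the separating edges. ∎

### 2.4 Walks with Few Edges

The next lemma is a deterministic, approximate variant of the algebraic method of [San04, BS19]. We prove it in Appendix A.

**Lemma 2.8.** *Let $H$ be a graph with $N$ nodes and nonnegative edge lengths, and let $\beta,M\ge1$. There is a deterministic data structure of size $\tilde O(N^2\beta/\epsilon)$, built in time polynomial in this bound, that supports the following query.*

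*The input is a set $K$ of $k\ge1$ nodes and edges, together with a node $y$ and a set $X$ of nodes of $H-K$. In time $\tilde O(k(k+|X|)\beta/\epsilon)$, it returns for each $x\in X$ a value $e(x,y)$ such that:*

1. *$e(x,y)\ge\delta_{H-K}(x,y)$;*
2. *if $1\le\ell\le M$ and $H-K$ has an $x$–$y$ walk with at most $\beta$ edges and length at most $\ell$, then $e(x,y)\le(1+\epsilon)\ell$.*

*Here $\tilde O$ hides factors polylogarithmic in $NM\beta/\epsilon$. The set $K$ may also be empty, at the cost of the case $k=1$.*

We always take $M=6n^4$, and the hidden factors will be polylogarithmic in $n$. The only edges that we delete individually are edges of $G$. So if our constructions create parallel edges, it suffices to keep the shortest.

## 3 A $(1+\epsilon)$-Stretch Oracle with $\tilde O(dn^2)$ Space

### 3.1 Data Structure

Let $Z=O(L^5d)$ bound both the number of zones and the number of affected clusters in Lemma 2.5. This bound does not depend on $\sigma$. For every power of two $\rho$ with $1\le\rho\le2n^4$, we build a separate auxiliary graph $H$ at the scale
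$$\sigma=\frac{\epsilon\rho}{\lambda Z},\qquad\text{so that}\qquad \Delta Z=\epsilon\rho .$$
It remains to describe its gadgets.

**Hubs.** Let $\eta=\epsilon\sigma/(10L)$. On a path of length at most $4R$, we can greedily choose at most $4R/\eta+1=\tilde O(1/\epsilon)$ vertices, called *hubs*, so that every vertex is within distance $\eta$ of a hub along the path. Fix hubs on every rod. For a vertex $a$ on a rod, let $\hat a$ be such a nearby hub of that rod.

**Bridges.** Let $C'$ be a proper descendant of $C$. A *bridge from $C'$ to $C$* is a triple $(r',Q,r)$ such that:

- $r'$ is a rod of $C'$, and $r$ is a rod of $C$;
- $Q$ is a path in $G[C']$ that starts on $r'$;
- the last vertex of $Q$ is joined to $r$ by an edge, and $Q$ together with this edge has length at most $\sigma$.

Two such bridges *conflict* if they have the same $r'$, or the same $r$, or intersecting paths $Q$. For every pair $(C',C)$, choose a maximal conflict-free family of bridges by repeated shortest-path computations. Fix hubs on each chosen path $Q$. The hubs of a chosen bridge are those of $r'$, $Q$ and $r$.

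**The gadget of $C$.** For each $x\in C$, add a node $x_C$, located at $x$ and joined to $x$ by an edge of length zero. Let $r(x)$ be the vertex set of the rod of $C$ containing $x$, or $\emptyset$ if $x\notin\mathrm{bag}(C)$. Add three further types of edges.

1. For every $a\in\mathrm{bag}(C)$, join $a$ to $\hat a_C$ by an edge of length $\eta$.
2. For every two hubs $a,b$ of rods of $C$, join $a_C$ to $b_C$ by an edge of length $\delta_{G[C]}(a,b)$.
3. Let $C'$ be a proper descendant of $C$. For every hub $m$ of a chosen bridge from $C'$ to $C$, and every hub $a$ of a rod of $C'$ or of $C$, join $m_C$ to $a_C$ by an edge of length
$$\delta_{G[C'\cup r(m)\cup r(a)]}(m,a),$$
provided this is finite.

The graph $H$ has $\tilde O(n)$ nodes. We preprocess it by Lemma 2.8, with the value $\beta=\tilde O(d/\epsilon)$ from Lemma 3.4 below. For each pair $(C',C)$ we also store search trees that find the chosen bridge with a given $r'$, with a given $r$, or with a given vertex on $Q$.

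### 3.2 Query Algorithm

Call a chosen bridge $(r',Q,r)$ *broken* if $r'$ or $r$ is pruned, or if $Q$ meets $F$. For each $\rho$, delete from $H$ the set $D$ and the interval nodes and gates specified in Section 2.3. In addition, for every affected cluster $C$, delete $x_C$ whenever $x$ is:

- a hub of a pruned rod of $C$ or of a descendant of $C$; or
- a hub of a broken bridge to $C$ from an *affected* proper descendant.

Let $e_\rho$ be the value that Lemma 2.8 returns for $u$ and $v$. The answer is
$$\min_\rho\,(e_\rho+5\epsilon\rho).$$

**Lemma 3.1.** *For each $\rho$ there are $\tilde O(d^2/\epsilon)$ deletions, and they can be listed in that time.*

*Proof.* Fix an affected cluster $C$, and put $f_C=|F\cap C|$. It has at most $Lf_C$ affected descendants. Together, $C$ and its descendants have $\tilde O(f_C)$ pruned rods.

For a fixed descendant, each pruned rod breaks at most one chosen bridge, and each vertex of $F$ lies on at most one chosen path $Q$. So $\tilde O(f_C)$ of its bridges to $C$ are broken, and the search trees find them. The gadget of $C$ thus loses $\tilde O(f_C^2/\epsilon)$ nodes. Now sum over $C$ using (1), and add the deletions counted in Lemma 2.5. ∎

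### 3.3 Proof of Correctness

We first show that $H_D$ cannot underestimate a distance by much.

**Lemma 3.2.** *For every $\rho$, we have $\delta_{G-D}(u,v)\le\delta_{H_D}(u,v)+5\epsilon\rho$.*

*Proof.* For an affected cluster $C$, let $Y_C$ be the set of vertices within distance $2\Delta$ of its core in $G-F$. By Lemma 2.2, any two vertices of $Y_C$ are at distance at most $5\Delta$ in $G-D$.

We claim that every unsafe edge of $H_D$ belongs to the gadget of an affected cluster $C$ and has both locations in $Y_C$. Edges outside the gadgets are safe by Section 2.3, and the zero-length edges $xx_C$ are safe. Consider any other surviving edge of the gadget of a cluster $C$.

*Type 1.* Since $\hat a_C$ survives, its rod is unpruned and avoids $F$. The edge is safe.

*Type 2.* If $C$ is unaffected, the edge is safe. Otherwise both locations are on unpruned rods, so they lie in $Y_C$.

*Type 3, with $C'$ unaffected.* Each of $m$ and $a$ either lies in $C'$ or is a hub of a rod of $C$. In the latter case the rod is unpruned, because the copy of the hub survives. Hence $C'\cup r(m)\cup r(a)$ avoids $F$, and the edge is safe.

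*Type 3, with $C'$ affected.* Then $C$ is affected too. Since $m_C$ survives, its bridge is not broken. The bridge gives a path of length at most $\sigma$ in $G-F$ from the core of $C'$ to the core of $C$. So $Y_C$ contains this path and, by Lemma 2.2, both cores. In particular $m\in Y_C$. Since $a_C$ survives, $a$ lies in one of the two cores. This proves the claim.

Now follow the locations of a $u$–$v$ walk in $H_D$. Replace each safe edge by a path in $G-D$ that is no longer. On reaching an unsafe edge of a cluster $C$, go directly to the end of the walk's last unsafe edge of $C$, at cost at most $5\Delta$. Each affected cluster is charged at most once, so the added length is at most $5\Delta Z=5\epsilon\rho$. ∎

Next we show that $H_D$ contains a good walk with few edges.

**Lemma 3.3.** *The gadgets are $11L$-accurate.*

*Proof.* Fix a hierarchy. We prove the following claim by induction on $i$.

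> Let $C$ be an unaffected cluster whose subtree has at most $i$ levels. Let $P$ be a path in $G[C]$ of length at most $\sigma$, from a padded vertex $x$ to a vertex $a\in\mathrm{bag}(C)$, with no other vertex in $\mathrm{bag}(C)$. Then $H_D$ has an $x$–$\hat a$ walk with at most $4i$ edges and length at most $|P|+4i\eta$.

All vertices of $C$ survive, as do the gadgets of $C$ and its descendants. If $x=a$, use the walk $a,\hat a_C,\hat a$.

Otherwise $P[x,a)$ lies in a child of $C$, since $x$ is padded. Let $C'$ be the deepest cluster containing $P[x,a)$. By Observation 2.3, this subpath has a first vertex $a'$ in $\mathrm{bag}(C')$. The induction hypothesis for $C'$ and $P[x,a']$ gives a walk from $x$ to $\hat a'$. It suffices to continue to $\hat a$ with at most four edges and length at most $|P[a',a]|+4\eta$.

The rod of $a'$, the path $P[a',a)$ and the rod of $a$ form a bridge from $C'$ to $C$. By maximality it conflicts with a chosen bridge, possibly itself. There are two cases.

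- The two bridges share a rod. Then $\hat a'$ or $\hat a$ is a hub of the chosen bridge. So a type 3 edge joins $\hat a'_C$ to $\hat a_C$, and its length is at most $|P[a',a]|+2\eta$.
- The path $P[a',a)$ meets the chosen path $Q$ at a vertex $z$. Let $m$ be a hub of $Q$ within distance $\eta$ of $z$ along $Q$. The type 3 edges from $\hat a'_C$ to $m_C$ and from $m_C$ to $\hat a_C$ have lengths at most $|P[a',z]|+2\eta$ and $|P[z,a]|+2\eta$.

Adding a zero-length edge at each end proves the claim.

Now let $P$ be as in Definition 2.6, and let $C$ be the deepest cluster containing it. Let $a$ and $b$ be the first and last vertices of $P$ in $\mathrm{bag}(C)$. Apply the claim from both ends of $P$. Join $\hat a$ to $\hat b$ by two zero-length edges and a type 2 edge, whose length is at most $|P[a,b]|+2\eta$. The resulting walk has at most $8L+3\le11L$ edges, and its length exceeds $|P|$ by at most $(8L+2)\eta\le\epsilon\sigma$. ∎

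**Lemma 3.4.** *If $\delta_{G-D}(u,v)\le\rho$, then $H_D$ has a $u$–$v$ walk with length at most $\delta_{G-D}(u,v)+5\epsilon\rho$ and at most $\beta=\tilde O(d/\epsilon)$ edges.*

*Proof.* Traverse a shortest $u$–$v$ path $P$ in $G-D$. At a dirty vertex, choose a zone containing it, jump to the last vertex of $P$ in that zone, and continue with the next edge of $P$. No zone is used twice. This divides $P$ into at most $Z$ jumps and at most $Z+1$ clean subpaths, separated by at most $2Z$ edges.

Apply Lemma 2.5 to the jumps and Lemma 2.7 to the clean subpaths. We obtain a walk of length at most
$$|P|+3\Delta Z+\epsilon\big(|P|+(Z+1)\sigma\big)\le|P|+5\epsilon\rho .$$
Its number of edges is at most
$$\beta:=5Z+(11L+1)(\rho/\sigma+Z+1)=\tilde O(d/\epsilon). \qquad ∎$$

By Lemma 3.2 and Lemma 2.8, the answer is at least $\delta:=\delta_{G-D}(u,v)$. In particular, it is infinite when $\delta$ is.

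If $\delta$ is finite, take the $\rho$ with $\delta\le\rho<2\delta$. By Lemma 3.4 and Lemma 2.8, the answer is at most
$$(1+\epsilon)(1+10\epsilon)\delta+10\epsilon\delta=(1+O(\epsilon))\delta .$$

We use Lemma 2.8 on $O(\log n)$ graphs, with $N=\tilde O(n)$, $\beta=\tilde O(d/\epsilon)$ and $k=\tilde O(d^2/\epsilon)$. The oracle therefore has
$$\begin{array}{rl}\text{space}&\tilde O(\epsilon^{-2}dn^2),\\ \text{query time}&\tilde O(\epsilon^{-4}d^5),\\ \text{stretch}&1+O(\epsilon).\end{array}$$

## 4 A $(1+\epsilon)$-Stretch Oracle for Any Number of Failures

### 4.1 Data Structure

We now use different gadgets, made of stars. They resemble the hopsets that Bernstein, Probst Gutenberg and Saranurak [BGS21] build from coverings by balls.

Fix a scale $\sigma$ and a cluster $C$. In the construction and in Lemma 4.1, distances and balls $B(\cdot,\cdot)$ are taken in $G[C]$. Put
$$q=\lceil36/\epsilon\rceil,\qquad s_i=\sigma q^{\,i-t}\quad(0\le i\le t).$$
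Balls have between $1$ and $n$ vertices. So for every $x\in C$ there is an $i<t$ with
$$|B(x,s_{i+1})|\le n^{1/t}\,|B(x,s_i)|.$$
Call the least such $i$ the *type* of $x$.

For each $i$, choose a maximal set of vertices of type $i$ at pairwise distance greater than $2s_i$. These are the *centers*. For a center $c$ of type $i$, add a *star node* located at $c$. Join it to every $x\in B(c,s_{i+1}/4)$ by an edge of length $\delta_{G[C]}(c,x)$.

A query deletes a star node if its ball $B(c,s_{i+1}/4)$ meets $F$. A ball contains the shortest paths from its center to its vertices, so every surviving star edge is safe.

**Lemma 4.1.** *Each vertex of $C$ is adjacent to at most $tn^{1/t}$ star nodes of $C$. The gadgets are $27q^{t-1}$-accurate.*

*Proof.* Suppose a vertex is adjacent to the star nodes of centers $c_1,\dots,c_m$ of type $i$. Number them so that $|B(c_1,s_i)|$ is smallest. The balls $B(c_j,s_i)$ are disjoint, and they all lie in $B(c_1,s_{i+1})$. Hence $m\le n^{1/t}$, which proves the first claim.

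Let $C$ be unaffected, and let $P$ be a path in $G[C]$ of length at most $\sigma$. We follow $P$ in rounds. Suppose the current vertex $x$ has type $i$. By maximality, some center $c$ of type $i$ is within distance $2s_i$ of $x$. Let $y$ be the last vertex of $P$ with $|P[x,y]|\le s_{i+1}/8$.

Since $q\ge16$, both $x$ and $y$ are adjacent to the star node of $c$. Go from $x$ to $y$ through this node, at cost at most $|P[x,y]|+4s_i$. If $y$ is the end of $P$, stop. Otherwise take the next edge of $P$ and begin a new round.

Every round but the last advances along $P$ by more than $s_{i+1}/8=qs_i/8$. Its excess cost $4s_i$ is thus at most $32/q$ times its advance. The last round has excess at most $4\sigma/q$. So the total excess is at most $36\sigma/q\le\epsilon\sigma$. There are at most $8\sigma/s_1+1\le9q^{t-1}$ rounds, each with at most three edges. ∎

For every integer $0\le j\le4\log n$, build the hierarchies, interval nodes, gates and star gadgets at the scale
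$$\sigma_j=\epsilon2^j/\lambda,\qquad\text{for which}\qquad\Delta_j=\epsilon2^j .$$
Attach all of them to a single copy of $G$. The resulting graph $H$ has $\tilde O(n)$ nodes.

We preprocess $H$ by Lemma 2.8, with the value $\beta=\tilde O(q^{t-1}/\epsilon)$ from Lemma 4.2 below. Each vertex also stores its adjacent star nodes. Nothing in this construction depends on the number of failures.

### 4.2 Query Algorithm

Delete $D$ and, at every scale, the interval nodes, gates and star nodes specified above. By (1), Lemma 2.5 and Lemma 4.1, there are $k=\tilde O(n^{1/t}|D|)$ deletions, and they can be listed in that time.

The *portals* are $u$, $v$, and one vertex from each zone at each scale. There are $\tilde O(|D|)$ of them. Call Lemma 2.8 once for each target portal to obtain $e(p,p')$ for all pairs of portals. Output the $u$–$v$ distance in the complete directed graph on the portals with arc lengths $e(p,p')$.

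### 4.3 Proof of Correctness

All edges of $H_D$ are safe, so the output is at least $\delta_{G-D}(u,v)$. For the upper bound, we show that from any portal we can make progress toward $v$ using few edges. The argument adapts the analysis of paths that stay far from the failures in [CCFK17, DGR21].

**Lemma 4.2.** *Let $p\ne v$ be a portal connected to $v$ in $G-D$. There are a portal $p'$ and a number $1\le\ell\le n^4$ such that:*

1. *$\delta_{G-D}(p',v)\le\delta_{G-D}(p,v)-(1-\epsilon)\ell$;*
2. *$H_D$ has a $p$–$p'$ walk with length at most $(1+7\epsilon)\ell$ and at most $\beta=\tilde O(q^{t-1}/\epsilon)$ edges.*

*Proof.* Let $P$ be a shortest $p$–$v$ path in $G-D$. Assign to each vertex $z\ne p$ of $P$ the scale $\sigma_i$ for which $2^i\le|P[p,z]|<2^{i+1}$. Let $x$ be the first vertex after $p$ that equals $v$ or is dirty at its assigned scale. Put $\ell=|P[p,x]|$, and let $\sigma_j$ be the scale of $x$.

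If $x=v$, take $p'=v$. Otherwise take the portal of a zone that contains $x$ at scale $\sigma_j$. By Lemma 2.5, $\delta_{G-D}(x,p')\le\Delta_j\le\epsilon\ell$. This gives the first claim. By the same lemma, $H_D$ joins $x$ to $p'$ by at most three edges of total length at most $3\epsilon\ell$.

For $i\le j$, the vertices strictly between $p$ and $x$ that have scale $\sigma_i$ form a subpath $P_i$, possibly empty. It has length less than $2^i$ and is clean at scale $\sigma_i$. Lemmas 2.7 and 4.1 replace it by a walk with at most $(27q^{t-1}+1)(\lambda/\epsilon+1)$ edges. The length increases by at most $\epsilon(2^i+\sigma_i)\le2\epsilon2^i$.

These increases sum to at most $4\epsilon2^j\le4\epsilon\ell$. Join the walks by the $O(\log n)$ remaining edges of $P[p,x]$, and append the walk from $x$ to $p'$. This proves the second claim. ∎

Suppose $u$ and $v$ are connected in $G-D$, and apply Lemma 4.2 repeatedly, starting from $u$. Each step reduces the distance to $v$ by at least $1/2$, so the process reaches $v$. The numbers $\ell$ sum to at most $\delta_{G-D}(u,v)/(1-\epsilon)$. By Lemma 2.8, the output is at most
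$$\frac{(1+\epsilon)(1+7\epsilon)}{1-\epsilon}\,\delta_{G-D}(u,v).$$

We make $\tilde O(|D|)$ calls to Lemma 2.8, with $k=\tilde O(n^{1/t}|D|)$ and $\beta/\epsilon=\tilde O(q^{t+1})$. The oracle therefore has
$$\begin{array}{rl}\text{space}&\tilde O(q^{t+1}n^2),\\ \text{query time}&\tilde O(q^{t+1}n^{2/t}|D|^3),\\ \text{stretch}&1+O(\epsilon).\end{array}$$

## 5 Arbitrary Weights and the Combined Oracle

*Proof of Theorem 1.1.* It remains to remove the bound on the weights. We use the reduction of [CCFK17, Lemma 4.1], also used in [DGR21]. We recall its proof because our failures are of both kinds.

For each integer $0\le i\le\log_nW$, form a graph $G^i$ by keeping the edges of weight $w<n^{i+1}$ and giving them weight $\lceil w/n^{i-2}\rceil\in[1,n^3]$. Build the oracle of Section 3 or Section 4 for each $G^i$. Its answers, multiplied by $n^{i-2}$, never underestimate distances in $G-D$.

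Given a query, use binary search to find the least $i$ for which $u$ and $v$ are connected in $G^i-D$. This takes $O(\log\log W)$ oracle queries. If there is no such $i$, output $\infty$.

Otherwise $\delta_{G-D}(u,v)<n^{i+2}$. So the heaviest edge of a shortest path has weight in $[n^j,n^{j+1})$ for some $j\in\{i,i+1\}$. Rounding in $G^j$ lengthens this path by at most $n\cdot n^{j-2}\le\delta_{G-D}(u,v)/n$. Output the smaller of the rescaled answers for $G^i$ and, if it exists, $G^{i+1}$. The stretch grows by a factor of at most $1+1/n\le1+\epsilon$. ∎

*Proof of Corollary 1.2.* Put $t=\lceil\sqrt{\log n}\,\rceil$ and
$$\Lambda=n^{2/t}(c_0/\epsilon)^{t+1}=2^{O(\sqrt{\log n})}.$$
Store oracle (b) for this $t$, and oracle (a) for every power of two $d\le2\Lambda$. The total space is $\tilde O(\Lambda n^2\log W)$.

If $|D|\le\Lambda$, use the copy of oracle (a) with $|D|\le d<2|D|$. Otherwise use oracle (b). Its query time is then $\tilde O(\Lambda|D|^3\log\log W)$, which is at most $\tilde O(|D|^4\log\log W)$. ∎

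## Appendix A: Proof of Lemma 2.8

Replace each node $x$ by an arc $x^-\to x^+$ of length zero. Replace each edge $xy$ by arcs $x^+\to y^-$ and $y^+\to x^-$ of the same length as the edge. A query for $(x,y)$ becomes a query for $(x^-,y^+)$, and every deletion becomes one or two arc deletions. This changes $N$, $\beta$ and $k$ by constant factors.

So assume that $H$ is directed, that $K$ consists of $k$ distinct arcs, and that $x\ne y$. All norms below are $\ell_\infty$ norms.

**Encoding the lengths.** We treat each power of two $\theta\in[1,2M]$ separately, and return the smallest of the resulting estimates. Put
$$g=\lceil\log(16N)\rceil,\qquad \gamma=\frac{\epsilon\theta}{2\beta(g+1)},\qquad b=\lceil2\theta/\gamma\rceil=\tilde O(\beta/\epsilon).$$
Let $A$ be the $N\times N$ matrix with entry $2^{-g-\lceil w/\gamma\rceil}$ for each arc of length $w$, and zeros elsewhere. Then $\|A\|\le1/16$.

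Obtain $A_K$ from $A$ by zeroing the entries of the deleted arcs, and let
$$s=(I-A_K)^{-1}[x,y]=\sum_{j\ge1}A_K^j[x,y].$$
This is a sum of positive terms, one for each $x$–$y$ walk in $H-K$. At most $N^j$ of these walks have $j$ arcs, so
$$s\le\tfrac1{15}\,2^{-\delta_{H-K}(x,y)/\gamma}. \tag{2}$$
If some walk has at most $\beta$ arcs and length at most $\ell\le\theta$, then its term alone gives
$$s\ge2^{-\ell/\gamma-\beta(g+1)}=2^{-(\ell+\epsilon\theta/2)/\gamma}\ge2^{-b}. \tag{3}$$

Below we compute $\tilde s$ with $|\tilde s-s|\le2^{-b-2}$. If $\tilde s<2^{-b-1}$, the estimate for $\theta$ is $\infty$. Otherwise $2s/3\le\tilde s\le2s$. In that case, let $m$ be the integer with $2\tilde s\le2^{-m}<4\tilde s$, and let the estimate be $\gamma m$. Note that $s\le2^{-m}\le8s$.

By (2), every estimate is at least $\delta_{H-K}(x,y)$. Now suppose there is a walk as in the lemma, and take $\theta\in[\ell,2\ell)$. By (3), the estimate for this $\theta$ is finite and at most $\ell+\epsilon\theta/2\le(1+\epsilon)\ell$.

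**The update.** Let $S=(I-A)^{-1}$. This matrix is nonnegative, and $\|S\|\le16/15$. Write the deleted arcs as $x_i\to y_i$, with $a_i=A[x_i,y_i]$. The Woodbury identity gives
$$s=S[x,y]-\phi^{\mathsf T}(I+T)^{-1}\psi,$$
where
$$\phi_i=S[x,x_i]\,a_i,\qquad \psi_i=S[y_i,y],\qquad T_{ij}=S[y_i,x_j]\,a_j .$$

Grouping the deleted arcs by their tails shows that $\|T\|\le\|S\|\,\|A\|\le1/15$. Thus $\|(I+T)^{-1}\|\le15/14$, and all entries of $\phi$ and $\psi$ are at most $2$. Errors in the entries of $S$ are therefore amplified by at most a factor $\mathrm{poly}(k)$.

Since $k\le N^2$, it suffices to store $S$ to $b+O(\log N)$ bits after the binary point, rounded down, together with the exponents of the entries of $A$. This takes $\tilde O(N^2b)$ space and $\mathrm{poly}(N,b)$ preprocessing time. Rounding down preserves the bound on $\|T\|$.

**Solving the system.** We use iterative refinement. Given a vector $\xi$ with $\|\xi\|\le1$ and a power of two $B$, we find a vector $z$ with $O(B)$-bit entries such that
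$$\|\xi-(I+T)z\|\le2^{-B-2}.$$
For $B=1$, it suffices to round $\xi$ to within $1/32$. For $B\ge2$, proceed as follows.

1. Solve recursively for $\xi$ with parameter $B/2$, obtaining $z_1$.
2. Compute the residual $\xi-(I+T)z_1$ to within $2^{-B-3}$, obtaining $\xi'$. Then $\|\xi'\|\le2^{-B/2-1}$.
3. Solve recursively for $2^{B/2+1}\xi'$ with parameter $B/2$, obtaining $z_2$.
4. Return $z=z_1+2^{-B/2-1}z_2$.

The residual of $z$ has norm at most $2^{-B-3}+2^{-B/2-1}\cdot2^{-B/2-2}=2^{-B-2}$, as required. Step 2 reads only the first $B+O(\log k)$ bits of each entry of $T$ and $\xi$. With fast integer multiplication it takes $\tilde O(k^2B)$ time, and so the whole recursion takes $\tilde O(k^2B)$ time.

Apply this to $\xi=\psi/2$ with a sufficiently large $B=O(b+\log N)$. Since $\|(I+T)^{-1}\|\le15/14$, we obtain $(I+T)^{-1}\psi$ to the required precision. This vector does not depend on $x$, so each $x\in X$ costs only a further $\tilde O(kb)$ time. The total is $\tilde O(k(k+|X|)\beta/\epsilon)$. ∎
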